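\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{ques}[teo]{Question}
\numberwithin{equation}{section}

\title[A geometric criterion for rational approximation]{A geometric criterion for rational approximation on compact plane sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a compact set $K\subset\C$, write $A(K)$ for the algebra of continuous functions on $K$ that are analytic at its interior points, and $R(K)$ for the uniform closure of the rational functions with poles off $K$. A geometric characterization of the sets with $R(K)=A(K)$ is given. It rests on a Wiener type test, which measures both the size of $\C\setminus K$ near a point and its deviation from a straight line. The two algebras coincide if and only if the boundary points at which $\C\setminus K$ is thin can be covered by countably many rectifiable curves and a removable set. Equivalently, $\C\setminus K$ and $\C\setminus\inte K$ are thin at the same points. It is also shown that size alone does not decide the question.
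\end{abstract}

\maketitle

\section{Introduction}
Let $K\subset\C$ be compact. We denote by $R(K)$ the algebra of uniform limits on $K$ of rational functions with poles off $K$. It is contained in the algebra $A(K)$ of continuous functions on $K$ that are analytic in $\inte K$. The basic problem of rational approximation is to decide when the two are equal.

Vitushkin \cite{Vit} proved that $R(K)=A(K)$ if and only if $D\setminus K$ and $D\setminus\inte K$ have the same continuous analytic capacity $\alpha$ for every bounded open set $D$. (The capacities $\alpha$ and $\gamma$ are recalled at the end of this section.) Tolsa \cite{T03,T04} later described both capacities, up to constants, by the curvature of measures. Together these results reduce the problem to comparing two extremal problems in every disc. They do not tell at which points approximation fails, or what the complement of $K$ looks like there. The lack of a geometric characterization is pointed out by Mas-Blesa \cite{Mas}. Answering a question of O'Farrell, he showed that equality can fail even for a set of the form $(K_1\times[0,1])\cup([0,1]\times K_2)$.

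For harmonic functions there is a pointwise answer. By the theorem of Keldysh and Deny \cite{Kel,Deny}, approximation is possible exactly when $\C\setminus K$ and $\C\setminus\inte K$ are thin, in the sense of Wiener, at the same points. The $L^p$ theory was brought to a similar form by Hedberg and Wolff \cite{HW}. For $R(K)$ the obvious candidate is Melnikov's test for peak points \cite{Mel}, and it does not work; see Davie \cite{Davie} and Fernstr\"om \cite{Fer}. One is left with the following question.

\begin{ques}\label{ques}
Is there a geometric notion of thinness which governs uniform rational approximation? Can the equality $R(K)=A(K)$ be read from the behaviour of $\C\setminus K$ at the individual points of $\partial K$?
\end{ques}

We answer both parts in the affirmative. For a Borel set $E$ and an open disc $B(x,r)$, put
\begin{align*}
\theta_E(x,r)&=\frac{\alpha(E\cap B(x,r))}{r},\\
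\beta_E(x,r)^2&=\inf_{L\ni x}\frac1{r^3}\int_0^\infty\alpha\big(\{y\in E\cap B(x,r):\dist(y,L)^2>t\}\big)\,dt,
\end{align*}
where $L$ runs over the lines through $x$. The second quantity is a Jones $\beta$ number with capacity in place of mass, and $\beta_E^2\le\theta_E$. We say that $E$ is \emph{thin at $x$} if
\begin{equation}\label{thin}
\lim_{r\to0}\theta_E(x,r)=0\qquad\text{and}\qquad\int_0^1\beta_E(x,r)^2\,\theta_E(x,r)\,\frac{dr}r<\infty.
\end{equation}
Let $\W(F)$ be the family of Whitney squares of the complement of a closed set $F$, and let $\ell(W)$ be the side length of $W$. Our main result is the following.

\begin{teo}\label{main}
For every compact set $K\subset\C$ the following are equivalent.
\begin{itemize}
\item[(a)] $R(K)=A(K)$.
\item[(b)] The points of $\partial K$ at which $\C\setminus K$ is thin can be covered by countably many rectifiable curves and a Borel set of zero analytic capacity.
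\item[(c)] $\C\setminus K$ and $\C\setminus\inte K$ are thin at the same points.
\item[(d)] For every compact set $F\subseteq\partial K$ with $\alpha(F)>0$,
$$\sum_{W\in\W(F),\ \ell(W)\le1}\alpha(W\setminus K)=\infty.$$
\end{itemize}
\end{teo}

A point at which $\C\setminus K$ has positive upper capacity density is not thin. So (b) contains the classical sufficient conditions of this type (see \cite{Vit,GG}) and Tolsa's theorem on the inner boundary \cite{T04}. In the example of \cite{Mas}, approximation fails because a Cantor set of positive capacity in $\partial K$ is surrounded by holes of small total size. Condition (d) says that every failure is of this kind, once size is measured by capacity.

The test in (b) involves only the capacity of open sets, and this can be found without solving an extremal problem. Let $c(x,y,z)$ be the inverse of the circumradius of $x,y,z$, taken to be $0$ for degenerate triples. For a measure $\nu$ put
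$$M\nu(x)=\sup_{r>0}\frac{\nu(B(x,r))}r,\qquad c_\nu(x)^2=\iint c(x,y,z)^2\,d\nu(y)\,d\nu(z),$$
and let $U_\nu=M\nu+c_\nu$ be Verdera's potential \cite{Ver}. Given a bounded open set $V$, list its Whitney squares $S_1,S_2,\ldots$ in any order. Let $\sigma_n$ be the uniform measure on $S_n$ of mass $\ell(S_n)$. Go through the list, and keep $S_n$ if the sum of the measures $\sigma_j$ kept so far has potential at most $1$ at some point of $S_n$.

\begin{teo}\label{greedy}
The sum of the side lengths of the squares that are kept is comparable to $\alpha(V)$, with absolute constants.
\end{teo}

Thus thinness of $\C\setminus K$ is expressed by side lengths, distances and circumradii. The exceptional sets in (b) are also metric objects, by \cite{T03}. The same notion of thinness gives the sharp form of Runge's theorem on an arbitrary compact set.

\begin{teo}\label{runge}
Let $K,E\subset\C$ be compact. Every function that is continuous on the Riemann sphere and analytic off $E$ belongs to $R(K)$ if and only if the points of $E$ at which $\C\setminus K$ is thin form a set of zero continuous analytic capacity.
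\end{teo}

Lines cannot be removed from the test. In the next statement, the set for which approximation fails can be taken to have the larger complement.

\begin{teo}\label{sharp}
\begin{itemize}
\item[(a)] Let $\psi(r)\to0$ as $r\to0$. There is a compact set $K$ with $R(K)\ne A(K)$ such that, at every $x\in\partial K$, $\theta_{\C\setminus K}(x,r)\ge\psi(r)$ for all small $r$.
\item[(b)] There are a compact set $K$ with $R(K)=A(K)$ and a compact set $F\subseteq\partial K$ with $\alpha(F)>0$ such that $\theta_{\C\setminus K}(x,r)\le C(\log\frac1r)^{-1/2}$ for $x\in F$ and $r<1/2$.
\end{itemize}
\end{teo}

Examples as in (a) go back to \cite{Fer}; we include a short one for completeness.

The proofs depend on the deep theorems of Tolsa and of Azzam and Tolsa stated in Section \ref{s2}. The general plan follows \cite{HW}. Lemma \ref{whit} adapts part (b) of the First Main Lemma of \cite{T03}. Density properties of analytic capacity were studied by Mattila and Paramonov \cite{MP}, and its almost additivity on separated pieces by Eiderman, Reznikov and Volberg \cite{ERV}. The main new step is Lemma \ref{key}, which derives almost additivity from the smallness of the integral in \eqref{thin}.

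For a compact set $F$, the \emph{analytic capacity} is $\gamma(F)=\sup|f'(\infty)|$, the supremum being over functions analytic off $F$ and bounded by $1$. Here $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. If $f$ is also required to be continuous on $\C$, one obtains $\alpha(F)$. Both capacities are extended to all sets by taking suprema over compact subsets. One has $\alpha\le\gamma$, with equality on open sets.

Throughout, measures are finite, positive and compactly supported. We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Proof of the main result}\label{s2}
For a measure $\nu$, put $c^2(\nu)=\int c_\nu^2\,d\nu$ and
$$\theta_\nu(x,r)=\frac{\nu(B(x,r))}r,\qquad\beta_\nu(x,r)^2=\inf_L\frac1{r^3}\int_{B(x,r)}\dist(y,L)^2\,d\nu(y),$$
where now $L$ runs over all lines. Let
$$J_\nu(x)=\int_0^\infty\beta_\nu(x,r)^2\,\theta_\nu(x,r)\,\frac{dr}r.$$
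We say that $\nu$ has \emph{zero density} if $\theta_\nu(x,r)\to0$ as $r\to0$ for every $x$. We shall use the following results.

\begin{itemize}
\item[(T1)] (\cite{T03,T04}.) For compact $F$, $\gamma(F)$ is comparable to the supremum of $\|\mu\|$ over the measures on $F$ with $M\mu\le1$ and $c^2(\mu)\le\|\mu\|$. The same holds for $\alpha(F)$ if only measures of zero density are allowed.
\item[(T2)] (\cite{T02} and \cite{T03}.) $\gamma(\{U_\nu>t\})\lesssim\|\nu\|/t$ for every measure $\nu$ and every $t>0$.
\item[(AT)] (\cite{AT}.) If $M\mu\le1$, then $c^2(\mu)+\|\mu\|\approx\int J_\mu\,d\mu+\|\mu\|$.
\item[(V)] (\cite{Vit}; \cite[Theorem VIII.8.2]{Gam}.) If $R(K)=A(K)$, then $\alpha(D\setminus\inte K)=\alpha(D\setminus K)$ for all bounded open sets $D$. Conversely, if $\alpha(D\setminus\inte K)\le C\alpha(D\setminus K)$ for some $C$ and all open discs $D$, then $R(K)=A(K)$.
\end{itemize}

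For a nonempty closed set $F$, we take $\W(F)$ to consist of the maximal half-open dyadic squares $W$ with $\dist(W,F)\ge10\,\ell(W)$. They partition $\C\setminus F$, and
\begin{equation}\label{wh}
10\,\ell(W)\le\dist(y,F)\le23\,\ell(W)\qquad\text{for }y\in W.
\end{equation}
Hence each concentric square $3W$ misses $F$ and meets a bounded number of squares of $\W(F)$, all of size comparable to $W$. The squares $3W$ have bounded overlap.

The first two lemmas collect what we need about measures and their potentials. We write $\nu\le\lambda\gamma$ if $\nu(A)\le\lambda\gamma(A)$ for all Borel sets $A$, and similarly for $\alpha$. By regularity it is enough to test compact sets.

\begin{lema}\label{meas}
\begin{itemize}
\item[(a)] Suppose that $M\nu\le\lambda$, and that either $c^2(\nu)$ or $\int J_\nu\,d\nu$ is at most $\lambda^2\|\nu\|$. Then $\|\nu\|\lesssim\lambda\gamma(\supp\nu)$. If $\nu$ has zero density, then $\|\nu\|\lesssim\lambda\alpha(\supp\nu)$.
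\item[(b)] If $\nu\le\lambda\gamma$, then $M\nu\le\lambda$ and $c^2(\nu)+\int J_\nu\,d\nu\lesssim\lambda^2\|\nu\|$.
\item[(c)] Every bounded Borel set $E$ contains the support of a measure $\sigma\le\gamma$ with $\|\sigma\|\gtrsim\gamma(E)$. It also contains the support of a measure $\sigma\le\alpha$ of zero density with $\|\sigma\|\gtrsim\alpha(E)$.
\end{itemize}
\end{lema}

\begin{proof}
(a) By (AT), the measure $\nu/(C\lambda)$ is admissible in (T1) for a suitable absolute constant $C$.

(b) We may take $\lambda=1$. Since $\gamma(B(x,r))=r$, we have $M\nu\le1$. Put $A_0=\C$, $\nu_n=\nu|_{A_n}$ and $A_{n+1}=\{x\in A_n:c_{\nu_n}(x)>t\}$. By (T2), if $t$ is a large absolute constant then $\nu(A_{n+1})\le\nu(A_n)/2$. Classify each triple of points by the last set $A_n$ that contains all three. This gives
$$c^2(\nu)\le3\sum_n\int_{A_n\setminus A_{n+1}}c_{\nu_n}^2\,d\nu\le3t^2\|\nu\|.$$
The bound for $J_\nu$ follows from (AT).

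(c) Take a nearly extremal measure $\mu$ in (T1) for a suitable compact subset of $E$. By Chebyshev's inequality, $c_\mu^2\le2$ on a compact set $F\subseteq\supp\mu$ with $\mu(F)\ge\|\mu\|/3$. Part (a) applies to the restriction of $\mu$ to any compact subset of $F$. So we can take $\sigma=C^{-1}\mu|_F$.
\end{proof}

Part (c) contains Tolsa's theorem that $\gamma$ and $\alpha$ are countably semiadditive on Borel sets. We use this freely.

\begin{lema}\label{pot}
Let $\nu$ and $\sigma$ be measures without atoms.
\begin{itemize}
\item[(a)] $\displaystyle\int_0^\infty\frac{\nu(B(x,r))}{r^4}\,\inf_{L\ni x}\int_{B(x,r)}\dist(y,L)^2\,d\nu(y)\,\frac{dr}r\le c_\nu(x)^2$.
\item[(b)] $\displaystyle c_{\nu+\sigma}(x)^2\le c_\nu(x)^2+C\,M(\nu+\sigma)(x)\int\frac{d\sigma(u)}{|x-u|}$.
\item[(c)] If $|x-y|\le25\rho$, then $U_\nu(y)\le U_{\nu|_{B(y,\rho)}}(y)+C\,U_\nu(x)$.
\end{itemize}
\end{lema}

\begin{proof}
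Let $L_{u,z}$ be the line through $u$ and $z$. We use the elementary relations
\begin{equation}\label{curv}
c(y,u,z)=\frac{2\dist(y,L_{u,z})}{|y-u|\,|y-z|}\le\frac2{\max(|y-u|,|y-z|)}.
\end{equation}

(a) This is an argument of the kind used in \cite{MMV}. For $y,z\in B(x,r)$ we have $\dist(y,L_{x,z})\le r\,|x-y|\,c(x,y,z)$. Choose $L=L_{x,z}$ and average in $z$. The left side of (a) is then at most
$$\iint c(x,y,z)^2\,|x-y|^2\int_{|x-y|}^\infty\frac{dr}{r^3}\;d\nu(y)\,d\nu(z)=\frac12\,c_\nu(x)^2.$$

(b) By \eqref{curv}, $\int c(x,u,z)^2\,d(\nu+\sigma)(z)\lesssim M(\nu+\sigma)(x)/|x-u|$. Now integrate with respect to $\sigma$.

(c) For $r\ge\rho$ we have $\nu(B(y,r))\le26\,r\,M\nu(x)$. This settles the term $M\nu(y)$. It also shows that $\int_{|z-y|\ge\rho}|z-y|^{-2}\,d\nu(z)\lesssim M\nu(x)/\rho$.

Consider the pairs $(u,z)$ in the integral defining $c_\nu(y)^2$. Those in $B(y,\rho)^2$ give the local term. By \eqref{curv}, those with one point in $B(y,75\rho)$ and the other outside $B(y,\rho)$ contribute at most $C\,M\nu(x)^2$. In the remaining pairs both points lie outside $B(y,75\rho)$, and \eqref{curv} gives
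$$c(y,u,z)\lesssim c(x,u,z)+\frac{\rho}{|y-u|\,|y-z|}.$$
So they contribute at most $C\,U_\nu(x)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{greedy}]
Let $\nu_n$ be the sum of the measures $\sigma_j$, $j\le n$, that are kept, and let $\nu=\lim\nu_n$. We claim that
\begin{equation}\label{kept}
U_{\nu_n}\lesssim1\quad\text{on }S_n\text{, whenever $S_n$ is kept.}
\end{equation}
There is $x\in S_n$ with $U_{\nu_{n-1}}(x)\le1$, and Lemma \ref{pot}(b) gives $U_{\nu_n}(x)\lesssim1$. Let $y\in S_n$. On $B(y,\ell(S_n))$ the density of $\nu_n$ with respect to area is at most $C/\ell(S_n)$. So the restriction of $\nu_n$ to this disc has potential at most $C$ at $y$, again by Lemma \ref{pot}(b). Now \eqref{kept} follows from Lemma \ref{pot}(c).

Fix $N$. Given a disc, apply \eqref{kept} at a point of the disc lying in the last kept square $S_n$, $n\le N$, that meets it. This shows that $M\nu_N\lesssim1$. Ordering each triple of points by the indices of their squares, we also get
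$$c^2(\nu_N)\le3\sum_{n\le N,\ S_n\text{ kept}}\int c_{\nu_n}^2\,d\sigma_n\lesssim\|\nu_N\|.$$
Since $\supp\nu_N\subset V$, Lemma \ref{meas}(a) gives $\|\nu_N\|\lesssim\gamma(V)$. Hence $\|\nu\|\lesssim\gamma(V)$.

On a rejected square $U_\nu>1$, and on a kept square $M\nu\ge1/2$. Thus
\begin{equation}\label{dual}
\|\nu\|\lesssim\gamma(V)\qquad\text{and}\qquad U_\nu\ge1/2\ \text{ on }V.
\end{equation}
By (T2), $\gamma(V)\lesssim\|\nu\|$. Finally, $\gamma(V)=\alpha(V)$.
\end{proof}

The next three lemmas relate thinness to the sums in Theorem \ref{main}(d). We begin with a remark on measurability. A compact subset of $\{y\in E\cap B(x,r):\dist(y,L)^2>t\}$ remains in this set when $x,r,L,t$ are slightly changed. So the capacity of this set is lower semicontinuous in these parameters. By Fatou's lemma and the compactness of the set of directions, $\theta_E$ and $\beta_E$ are lower semicontinuous. In particular, the points at which $E$ is thin form a Borel set, which we call $e(E)$.

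Put
$$P_E(x)^2=\sup_{r>0}\theta_E(x,r)^2+\int_0^\infty\beta_E(x,r)^2\,\theta_E(x,r)\,\frac{dr}r.$$

\begin{lema}\label{key}
There is an absolute constant $\varepsilon>0$ with the following property. Let $E$ be a bounded Borel set, and let $F\neq\emptyset$ be a compact set on which $P_E\le\varepsilon$. Then
$$\alpha(E\cap F)=0\qquad\text{and}\qquad\sum_{W\in\W(F)}\alpha(E\cap W)\lesssim\alpha(E).$$
\end{lema}

\begin{proof}
Let $\kappa\in\{0,1\}$. Let $\nu$ be a measure of zero density, concentrated on $E$, such that $\nu|_W\le\kappa\alpha$ for every $W\in\W(F)$. Let $\Lambda$ be the least constant for which $\nu\le\Lambda\alpha$, and assume that $\Lambda<\infty$. We shall prove that
\begin{equation}\label{boot}
\Lambda\le C(\kappa+\varepsilon\Lambda).
\end{equation}

Put $\ell(y)=\ell(W)$ if $y\in W\in\W(F)$, and $\ell(y)=0$ if $y\in F$. Let $x$ be a point of $F$ nearest to $y$. If $r\ge\ell(y)$, then $B(y,r)\subseteq B(x,24r)$ by \eqref{wh}. Since $\nu(A)\le\Lambda\alpha(A\cap E)$ for all Borel sets $A$, integration over level sets gives
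$$\theta_\nu(y,r)\lesssim\Lambda\,\theta_E(x,24r),\qquad\beta_\nu(y,r)^2\lesssim\Lambda\,\beta_E(x,24r)^2.$$
Therefore, for every $y\in\C$,
\begin{equation}\label{large}
\sup_{r\ge\ell(y)}\theta_\nu(y,r)^2+\int_{\ell(y)}^\infty\beta_\nu(y,r)^2\,\theta_\nu(y,r)\,\frac{dr}r\lesssim\varepsilon^2\Lambda^2.
\end{equation}

If $y\in W$ and $r<\ell(W)$, then $B(y,r)\subseteq3W$. Moreover $\nu|_{3W}\le C\kappa\gamma$, because $3W$ is covered by a bounded number of Whitney squares. Together with \eqref{large}, this shows that $M\nu\lesssim\kappa+\varepsilon\Lambda$.

Now let $A$ be compact. By \eqref{large} and Lemma \ref{meas}(b),
\begin{align*}
\int_AJ_{\nu|_A}\,d\nu&\lesssim\varepsilon^2\Lambda^2\nu(A)+\sum_W\int_{A\cap3W}J_{\nu|_{A\cap3W}}\,d\nu\\
&\lesssim\varepsilon^2\Lambda^2\nu(A)+\kappa^2\sum_W\nu(A\cap3W)\lesssim(\kappa+\varepsilon\Lambda)^2\nu(A).
\end{align*}
Lemma \ref{meas}(a), applied to $\nu|_A$, gives $\nu(A)\lesssim(\kappa+\varepsilon\Lambda)\alpha(A)$. This is \eqref{boot}. We fix $\varepsilon=1/(2C)$, so that $\Lambda\le2C\kappa$.

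First let $\nu$ be the measure of zero density given by Lemma \ref{meas}(c) for $E\cap F$. Then $\kappa=0$ is allowed, so $\nu=0$ and $\alpha(E\cap F)=0$.

Next let $\W_0\subset\W(F)$ be finite. Let $\sigma_W$ be the measure of zero density given by Lemma \ref{meas}(c) for $E\cap W$, and put $\nu=\sum_{W\in\W_0}\sigma_W$. Then $\kappa=1$ is allowed, and $\Lambda$ is finite because $\W_0$ is. Hence
$$\sum_{W\in\W_0}\alpha(E\cap W)\lesssim\|\nu\|\le\Lambda\,\alpha(E)\lesssim\alpha(E).\qedhere$$
\end{proof}

To apply the lemma we have to localize. Let $E$ be any Borel set, and let $T\subseteq e(E)$ be a Borel set with $\alpha(T)>0$. We claim that there are an open disc $D$ and a compact set $F\subseteq T\cap D$ such that
\begin{equation}\label{loc}
\alpha(F)>0\qquad\text{and}\qquad P_{E\cap D}\le\varepsilon\ \text{ on }F.
\end{equation}
Indeed, $T$ is the union of the Borel sets
$$T_m=\Big\{x\in T:\ \sup_{r\le1/m}\theta_E(x,r)^2+\int_0^{1/m}\beta_E(x,r)^2\,\theta_E(x,r)\,\frac{dr}r\le\frac{\varepsilon^2}2\Big\}.$$
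By semiadditivity, there are $m$ and a disc $D$ of radius $1/(2m)$ such that $T_m\cap D$ contains a compact set $F$ with $\alpha(F)>0$. For $x\in F$ and $r\ge1/m$ we have
$$\beta_{E\cap D}(x,r)^2\le\theta_{E\cap D}(x,r)\le\frac{\theta_E(x,1/m)}{mr},$$
and \eqref{loc} follows. Taking $T=E\cap e(E)$, we obtain from Lemma \ref{key} the \emph{Kellogg property}.

\begin{coro}\label{kellogg}
For every Borel set $E$, $\alpha(E\cap e(E))=0$.
\end{coro}

The following lemma is a converse to Lemma \ref{key}.

\begin{lema}\label{conv}
Let $F\ne\emptyset$ be compact, and let $E$ be a bounded Borel set disjoint from $F$. If $\sum_{W\in\W(F)}\alpha(E\cap W)<\infty$, then $\gamma(F\setminus e(E))=0$.
\end{lema}

\begin{proof}
Let $\tau$ be the measure which is uniform on each $W\in\W(F)$ and gives it the mass $\alpha(E\cap W)$. Let $x\in F$. A Whitney square that meets $B(x,r)$ has side at most $r/10$, so it lies in $B(x,2r)$. By semiadditivity,
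\begin{equation}\label{dens}
\alpha(E\cap B(x,r))\lesssim\tau(B(x,2r)).
\end{equation}
For any line $L$, the supremum of $\dist(\cdot,L)^2$ on a square is at most a constant times its mean on that square. Using semiadditivity for each $t$, we get
\begin{align*}
\int_0^\infty\alpha\big(\{y\in E\cap B(x,r):\dist(y,L)^2>t\}\big)\,dt
&\lesssim\sum_{W\cap B(x,r)\ne\emptyset}\tau(W)\sup_W\dist(\cdot,L)^2\\
&\lesssim\int_{B(x,2r)}\dist(y,L)^2\,d\tau(y).
\end{align*}
By Lemma \ref{pot}(a), the integral in \eqref{thin} is at most $Cc_\tau(x)^2$. By (T2), it is finite on $F$ outside a set of zero analytic capacity.

Let $\tau_\delta$ be the restriction of $\tau$ to the squares of side at most $\delta$. By \eqref{dens}, $\limsup_{r\to0}\theta_E(x,r)\lesssim M\tau_\delta(x)$ for every $x\in F$ and $\delta>0$. Since $\|\tau_\delta\|\to0$ as $\delta\to0$, (T2) shows that this upper limit vanishes on $F$ outside a set of zero analytic capacity.
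\end{proof}

It remains to produce convergent Whitney sums when Vitushkin's condition fails.

\begin{lema}\label{whit}
There is an absolute constant $C_0$ with the following property. Let $V$ be a bounded open set, and let $\mu\le\gamma$ be a measure with $\|\mu\|>C_0\gamma(V)$. Then there is a compact set $F\subseteq\supp\mu$ such that $\mu(F)>0$ and $\sum_{W\in\W(F)}\gamma(V\cap W)<\infty$.
\end{lema}

\begin{proof}
Take $\nu$ as in \eqref{dual}. Let $\delta=1/(4C)$, with $C$ the constant of Lemma \ref{pot}(c), and put
$$F=\{x\in\supp\mu:U_\nu(x)\le\delta\}.$$
This set is compact, because $U_\nu$ is lower semicontinuous. By (T2),
$$\mu(\C\setminus F)\le\gamma(\{U_\nu>\delta\})\lesssim\gamma(V)/\delta.$$
So $\mu(F)>0$ if $C_0$ is large enough.

Let $y\in V\cap W$ with $W\in\W(F)$. Apply Lemma \ref{pot}(c) with $\rho=\ell(W)$ and with $x$ a point of $F$ nearest to $y$. Since $U_\nu(y)\ge1/2$, we obtain $U_{\nu|_{3W}}(y)\ge1/4$. By (T2), $\gamma(V\cap W)\lesssim\nu(3W)$. The sum of these terms is at most $C\|\nu\|$.
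\end{proof}

We can now put the pieces together.

\begin{lema}\label{comp}
Let $\Omega$ be an open set and $E$ a Borel set. The following are equivalent.
\begin{itemize}
\item[(i)] There is a constant $C$ such that $\alpha(D\cap E)\le C\alpha(D\cap\Omega)$ for every bounded open set $D$.
\item[(ii)] $\alpha(E\cap e(\Omega))=0$.
\item[(iii)] For every compact set $F\subseteq E\setminus\Omega$ with $\alpha(F)>0$,
\begin{equation}\label{sum}
\sum_{W\in\W(F),\ \ell(W)\le1}\alpha(\Omega\cap W)=\infty.
\end{equation}
\end{itemize}
\end{lema}

\begin{proof}
If $D$ is an open neighbourhood of a compact set $F$, then all but finitely many of the squares in \eqref{sum} lie in $D$. So replacing $\Omega$ by $\Omega\cap D$ does not affect the convergence of the sum.

Suppose that (ii) fails. Apply \eqref{loc} to $\Omega$, with $T=E\cap e(\Omega)$. The resulting set $F$ misses $\Omega$, since an open set is not thin at its own points. By Lemma \ref{key}, the sum in \eqref{sum} converges. So (iii) fails.

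Suppose that (i) fails, and take $D$ for which the inequality is false with a very large constant. By semiadditivity and Lemma \ref{meas}(c), there is a measure $\mu\le\alpha$, supported in $(D\cap E)\setminus\Omega$, with $\|\mu\|>C_0\gamma(D\cap\Omega)$. Lemma \ref{whit} gives a compact set $F\subseteq(D\cap E)\setminus\Omega$ for which the sum in \eqref{sum} converges and $\alpha(F)\ge\mu(F)>0$. So (iii) fails.

Finally, suppose that (iii) fails for some $F$, and let $D_\delta$ be the open $\delta$-neighbourhood of $F$. By Lemma \ref{conv}, applied to $\Omega\cap D_1$, we have $\gamma(F\setminus e(\Omega))=0$. Hence $\alpha(F\cap e(\Omega))>0$, and (ii) fails. Moreover, by semiadditivity,
\begin{equation}\label{tail}
\alpha(D_\delta\cap\Omega)\lesssim\sum_{W\in\W(F),\ \ell(W)\le\delta}\alpha(\Omega\cap W)\longrightarrow0\qquad\text{as }\delta\to0.
\end{equation}
Since $\alpha(D_\delta\cap E)\ge\alpha(F)>0$, (i) fails too.
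\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Omega=\C\setminus K$ and $E=\C\setminus\inte K$ in Lemma \ref{comp}, so that $E\setminus\Omega=\partial K$. By (V), condition (i) is equivalent to (a). Condition (iii) is (d). Condition (ii) reads
\begin{equation}\label{null}
\alpha(\partial K\cap e(\C\setminus K))=0,
\end{equation}
and this is equivalent to (b) by Theorem \ref{struct} below.

Suppose that (a) holds. By (V), $E$ and $\Omega$ have the same capacity in every bounded open set. Hence $\theta_E=\theta_\Omega$ and $\beta_E=\beta_\Omega$, which gives (c).

Suppose that (c) holds. Then $\partial K\cap e(\Omega)\subseteq E\cap e(E)$, and \eqref{null} follows from Corollary \ref{kellogg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Put $\Omega=\C\setminus K$. We use Vitushkin's localization operator $T_\varphi$; see \cite[Chapter VIII]{Gam}. Let $f$ be continuous on the sphere, with modulus of continuity $\omega$, and let $\varphi$ be smooth and supported in $B(z,\delta)$. Then $T_\varphi f$ is continuous and vanishes at infinity, and
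$$\bar\partial T_\varphi f=\varphi\,\bar\partial f,\qquad\|T_\varphi f\|_\infty\lesssim\omega(2\delta)\,\delta\,\|\bar\partial\varphi\|_\infty.$$

Suppose that $\alpha(E\cap e(\Omega))=0$ and that $f$ is analytic off $E$. By Lemma \ref{comp},
$$\Big|\int f\,\bar\partial\varphi\,dA\Big|=\pi|(T_\varphi f)'(\infty)|\le C\,\omega(2\delta)\,\delta\,\|\bar\partial\varphi\|_\infty\,\alpha(B(z,\delta)\setminus K)$$
for all $z,\delta,\varphi$. This is Vitushkin's criterion for $f\in R(K)$; see \cite[Theorem VIII.8.1]{Gam}.

Suppose now that $\alpha(E\cap e(\Omega))>0$. By Lemma \ref{comp}, there is a compact set $F\subseteq E$ with $\alpha(F)>0$ for which \eqref{tail} holds. Let $f$ be continuous on the sphere and analytic off $F$, with $|f|\le1$, $f(\infty)=0$ and $f'(\infty)\ne0$. If $f\in R(K)$, then by Tietze's theorem $f$ is a uniform limit on the sphere of continuous functions $f_n$ that are analytic near $K$. Take $\varphi$ supported in $D_\delta$ and equal to $1$ near $F$. Then $T_\varphi f_n\to T_\varphi f=f$ uniformly, and each $T_\varphi f_n$ is analytic off a compact subset of $D_\delta\setminus K$. So $|f'(\infty)|\le\alpha(D_\delta\setminus K)$ for every $\delta>0$, which contradicts \eqref{tail}.
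\end{proof}

For the sets in O'Farrell's question the criterion takes the following form.

\begin{coro}
Let $K_1,K_2\subseteq[0,1]$ be compact, let $G_i=(0,1)\setminus K_i$, and let $K=(K_1\times[0,1])\cup([0,1]\times K_2)$. Then $R(K)=A(K)$ if and only if the points of $\partial K_1\times\partial K_2$ at which $G_1\times G_2$ is thin can be covered by countably many rectifiable curves and a Borel set of zero analytic capacity.
\end{coro}

\begin{proof}
The boundary of the unit square is a rectifiable curve, so we may ignore it. Inside the square, the complement of $K$ is $G_1\times G_2$, and $\partial K$ contains $\partial K_1\times\partial K_2$. Any other point $x\in\partial K$ inside the square has a coordinate in $G_1$ or in $G_2$. Then $G_1\times G_2$ contains segments of a fixed length passing arbitrarily close to $x$, so it is not thin at $x$. Now apply Theorem \ref{main}.
\end{proof}

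\section{Sets with $\alpha(E)=0$}
We now prove the description of the exceptional sets that was used above. It complements the description by curvature in (T1); compare the remarks in \cite[Section 1]{You}. The perfect set argument in the proof is of a standard type, as in \cite{BM}.

\begin{teo}\label{struct}
A Borel set $E$ satisfies $\alpha(E)=0$ if and only if it can be covered by countably many rectifiable curves and a Borel set of zero analytic capacity.
\end{teo}

\begin{proof}
A rectifiable curve has $\alpha=0$ by Morera's theorem. So the condition is sufficient, by semiadditivity.

Conversely, let $\alpha(E)=0$. We may assume that $E$ lies in a closed disc $D$. Let $\MM$ be the set of measures $\mu\le\gamma$ on $D$ with $\mu(D\setminus E)=0$. Since $\gamma$ is outer regular on compact sets, the inequality $\mu\le\gamma$ can be tested on open sets. It therefore defines a weak$^*$ compact metrizable set of measures, of which $\MM$ is a Borel subset.

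Let $\mu\in\MM$, and let $A\subseteq E$ be a compact set at whose points $\theta_\mu(x,r)\to0$. By Lemma \ref{meas}(b) and (a), applied to $\mu|_A$, we have $\mu(A)\lesssim\alpha(A)=0$. So $\mu$ is concentrated on the set $S_\mu$ of points where its upper linear density is positive. This is a Borel set of $\sigma$-finite length. Also $\mu\ll\HH^1$, because $M\mu\le1$.

We claim that $\MM$ is separable in the total variation norm. If not, there are $\eta>0$ and an uncountable subset of $\MM$ whose elements are at mutual distances greater than $\eta$. Let $\Phi$ be a continuous map from a complete separable metric space $Y$ onto $\MM$. Choose one preimage of each of these elements, and call the resulting set $T$. After discarding countably many points, $T$ has no isolated points.

The function $\|\Phi(y)-\Phi(y')\|$ is lower semicontinuous on $Y\times Y$. So every open set that meets $T$ contains two arbitrarily small closed balls $B,B'$, centred on $T$, such that this function exceeds $\eta$ on $B\times B'$. By iteration we get a continuous map $t\mapsto\mu_t$ from $\{0,1\}^{\mathbb N}$ into $\MM$ with $\|\mu_t-\mu_{t'}\|>\eta$ for $t\ne t'$.

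The average $\mu=\int\mu_t\,dt$ with respect to the coin-tossing measure belongs to $\MM$. Hence almost every $\mu_t$ is concentrated on $S_\mu$, and so belongs to $L^1(\HH^1|_{S_\mu})$. This is impossible, since that space is separable. The claim follows.

Let $\{\mu_j\}$ be dense in $\MM$, and put $S=\bigcup_jS_{\mu_j}$. Every measure in $\MM$ is concentrated on $S$. By Lemma \ref{meas}(c), $\gamma(E\setminus S)=0$. The set $S$ has $\sigma$-finite length. So, outside countably many rectifiable curves, it is a countable union of purely unrectifiable Borel sets of finite length. These have zero analytic capacity by David's theorem \cite{David}, and semiadditivity finishes the proof.
\end{proof}

\section{$R(K)=A(K)$ is not decided by the size of the complement}
In both examples $K$ is the closed disc $\overline{B}(0,5)$ with a sequence of open discs removed, which we call holes. The holes miss a compact set $F$ and accumulate exactly on $F$. Put $\Omega=\C\setminus K$. Every point of $\partial K\setminus F$ lies on the boundary of a hole or of $B(0,5)$, and there $\theta_\Omega(x,r)\gtrsim1$ for small $r$. So only the points of $F$ have to be examined.

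\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Choose $\rho_1\le1/10$ and $\rho_{n+1}\le\rho_n/10$ in such a way that $\psi(r)\le8^{-n}$ for $r\le10\rho_n$. Let $H$ be the set of sums $\sum_{k\ge1}\epsilon_k\rho_k$ with $\epsilon_k\in\{0,1\}$, and put $F=[0,1]\times H$. A countable union of rectifiable curves meets all but countably many of the horizontal segments of $F$ in zero length. A linear set of positive length has positive analytic capacity. Hence $\alpha(F)>0$ by Theorem \ref{struct}.

The holes of generation $n$ have radius $4^{-n}\rho_n$ and centres $(j\rho_n,\,p-\rho_n/2)$. Here $0\le j\le1/\rho_n$, and $p$ runs over the $2^n$ sums $\sum_{k\le n}\epsilon_k\rho_k$. Each hole is at a positive distance from $F$, and the radii of generation $n$ add up to at most $2^{1-n}$. So the capacity of the part of $\Omega$ within distance $\delta$ of $F$ tends to $0$ with $\delta$. By (V), $R(K)\ne A(K)$.

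Let $x\in F$ and $10\rho_n<r\le10\rho_{n-1}$. Then $B(x,r)$ contains at least $cr/\rho_n$ holes of generation $n$ with collinear centres. The analytic capacity of a linear set is a quarter of its length, so $\theta_\Omega(x,r)\gtrsim4^{-n}$. For large $n$ this exceeds $8^{-n+1}\ge\psi(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Put $\ell_n=(n+4)4^{-n-1}$, so that $\ell_0=1$ and $1/4<\ell_{n+1}/\ell_n\le5/16$. Start from the unit square, and replace each square of side $\ell_n$ by its four corner squares of side $\ell_{n+1}$. Let $F$ be the resulting Cantor set, and let $\mu$ be its natural probability measure. For $x\in F$ and $r\approx\ell_n$ we have $\theta_\mu(x,r)\approx1/(n+4)$. Hence $\mu$ has zero density, and $J_\mu(x)\le\int_0^\infty\theta_\mu(x,r)^2\,dr/r\lesssim1$ on $F$. By Lemma \ref{meas}(a), $\alpha(F)>0$.

Since $5/16<1/3$, no line meets three of the four children of a square. By compactness, every line stays at distance at least $c\ell_n$ from one of any three children of a square of generation $n$.

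For each $k$ that is a power of $2$, make a hole of radius $a_k=\ell_k/(10\sqrt k)$ at the centre of every square of generation $k$. These holes are at distance at least $\ell_k/12$ from $F$.

Let $Q$ be a square of generation $n\ge1$, and let $k$ be the power of $2$ with $n<k\le2n$. Let $\nu$ be the measure which is uniform and has mass $a_k$ on each hole of generation $k$ in $Q$. Then $\|\nu\|\approx\ell_n/\sqrt n$. For $y\in\supp\nu$,
$$\theta_\nu(y,r)\lesssim\begin{cases}\min(r/a_k,\ a_k/r)&\text{if }r\le\ell_k,\\ n^{-1/2}&\text{if }\ell_k\le r\le\ell_n,\\ \ell_n/r&\text{if }r\ge\ell_n.\end{cases}$$
As $k-n\le n$, it follows that $M\nu\lesssim1$ and that $J_\nu\lesssim1$ on $\supp\nu$. Lemma \ref{meas}(a), applied to the restrictions of $\nu$ to compact sets, gives $\nu(A)\lesssim\alpha(A\cap\Omega)$ for all Borel sets $A$. Each child of $Q$ carries a quarter of $\nu$. So, for $x\in F\cap Q$ and $2\ell_n\le r\le2\ell_{n-1}$,
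$$\theta_\Omega(x,r)\ge\beta_\Omega(x,r)^2\gtrsim n^{-1/2}.$$
The integral in \eqref{thin} is therefore at least $c\sum_n1/n=\infty$. No point of $\partial K$ is thin, and $R(K)=A(K)$ by Theorem \ref{main}.

It remains to bound $\theta_\Omega$ from above. Let $x\in F$ and $\ell_{n+1}/12<r\le\ell_n/12$, with $n\ge1$. The disc $B(x,r)$ meets only holes of generation greater than $n$, and these lie in a bounded number of squares $Q$ of generation $n$. In each such $Q$, the radii of the holes of generation at most $2n$ add up to at most $C\ell_n/\sqrt n$.

The other holes lie in the squares of generation $2n$ contained in $Q$. Let $y$ be a point of one of these squares, and let $n\le j<2n$. Take $u$ and $z$ in two different children of the square of generation $j$ that contains $y$, neither of them being the child that contains $y$. Then $c(y,u,z)\gtrsim1/\ell_j$. Therefore
$$c_{\mu|_Q}(y)^2\gtrsim\sum_{j=n}^{2n-1}\frac{4^{-2j}}{\ell_j^2}\gtrsim\frac1n.$$
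By (T2), the union of these squares has capacity at most $C\mu(Q)\sqrt n\approx\ell_n/\sqrt n$. By semiadditivity, $\theta_\Omega(x,r)\lesssim n^{-1/2}\approx(\log\frac1r)^{-1/2}$. For larger $r<1/2$ the bound is trivial.
\end{proof}

\end{document}
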